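\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ar}{\operatorname{Aut}_{\mathrm{rk}}(\Delta)}
\newcommand{\st}{\operatorname{st}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\Ab}{\mathrm{Ab}}

\begin{document}
\begin{center}
{\LARGE\bf Right-angled buildings with a single\\[3pt] commensurability class of lattices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
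\end{center}

\begin{abstract}
Let $\Delta$ be the right-angled building of a graph product of finite groups over a finite graph. We prove that all uniform lattices in $\Aut(\Delta)$ are weakly commensurable if and only if the graph has no flexible square, a condition that can be read off from the graph and the orders of the groups. This answers a question of Shepherd. When there is a flexible square, we construct infinitely many finite cube complexes with universal cover $\Delta$, no two of which have a common finite cover, and none of which has residually finite fundamental group. The classification includes all Davis complexes of right-angled Coxeter groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Two finite graphs with the same universal cover have a common finite cover \cite{Lei82}. Equivalently, any two uniform lattices $\La_1,\La_2$ in the automorphism group of a locally finite tree are \emph{weakly commensurable}: some conjugate of $\La_1$ shares a finite-index subgroup with $\La_2$. This fails for a product of two trees, where some uniform lattices are products of free groups and others are not residually finite \cite{Wis96,BM00}. One would like to know which complexes behave in the first way and which in the second. Right-angled buildings are a natural class in which to ask this, since they include trees, products of trees, Bourdon's buildings and the Davis complexes of right-angled Coxeter groups.

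Let $\cG$ be a finite simplicial graph with vertex set $I$, let $(G_i)_{i\in I}$ be finite groups of orders $q_i\geq2$, and let $\G$ be their graph product. Write $\Delta$ for the associated right-angled building and $\Aut(\Delta)$ for its group of cubical automorphisms. Extending work of Haglund \cite{Hag06} and Woodhouse \cite{Woo23}, Shepherd proved that a uniform lattice in $\Aut(\Delta)$ is weakly commensurable to $\G$ precisely when its convex subgroups are separable \cite{She24}. He then asked for which $\Delta$ all uniform lattices are weakly commensurable \cite[Question 1.8]{She24}.

The answer was known to be positive when $\Aut(\Delta)$ is discrete, when $\Delta$ is hyperbolic or hyperbolic relative to flats (by combining \cite{She24} with \cite{Ago13,Rey23}), and for the complexes of right-angled Artin groups over star-rigid graphs with no induced 4-cycle \cite{Hua18}. It was known to be negative for products of trees, for Artin groups over graphs with an induced 4-cycle \cite{Hua18}, and for certain products of Davis complexes \cite{AL26}. We settle every case.

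Let $\lk(i)$ be the set of neighbours of $i\in I$, let $\st(i)=\lk(i)\cup\{i\}$, and let $D$ be the group of automorphisms of $\cG$ that preserve the numbers $q_i$.

\begin{defn}(Flexible pairs and squares)\\
A pair $\{i,j\}$ of distinct non-adjacent vertices is \emph{flexible} if $\max(q_i,q_j)\geq3$, or if some element of $D$ fixes the star of one of the two vertices pointwise and moves the other. A \emph{flexible square} is an induced 4-cycle in $\cG$ both of whose diagonals are flexible pairs.
\end{defn}

\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item All uniform lattices in $\Aut(\Delta)$ are weakly commensurable.
\item Any two finite cube complexes with universal cover $\Delta$ have a common finite cover.
\item All uniform lattices in $\Aut(\Delta)$ are abstractly commensurable.
\item All uniform lattices in $\Aut(\Delta)$ are virtually special.
\item All uniform lattices in $\Aut(\Delta)$ are residually finite.
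\item $\cG$ has no flexible square.
\end{enumerate}
\end{thm}

Moreover, the number of weak commensurability classes is always one or infinity.

\begin{thm}\label{thm:wild}
If $\cG$ has a flexible square, then there are infinitely many finite cube complexes with universal cover $\Delta$ such that no two have a common finite cover and none has residually finite fundamental group.
\end{thm}

The lattice $\G$ is virtually special \cite[Proposition 5.11]{She24}, so (1) implies (2)--(5). By Theorem \ref{thm:wild}, each of (2)--(5) implies (6). It therefore suffices to prove that (6) implies (1), and to prove Theorem \ref{thm:wild}.

\subsection{Some corollaries}

If every $q_i\geq3$ then every induced 4-cycle is flexible. So a thick right-angled building has a single class of uniform lattices exactly when it is hyperbolic. At the other extreme, the answer depends on the symmetries of $\cG$.

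\begin{cor}
Let $\Delta$ be the Davis complex of the right-angled Coxeter group over $\cG$. All uniform lattices in $\Aut(\Delta)$ are weakly commensurable, unless $\cG$ has an induced 4-cycle $(s,t,a,b)$ and automorphisms $\sigma,\tau$ such that $\sigma$ fixes $\st(s)$ pointwise and moves $a$, while $\tau$ fixes $\st(t)$ pointwise and moves $b$. In that case there are infinitely many classes.
\end{cor}

We can also remove the star-rigidity hypothesis from \cite[Theorem 1.5]{Hua18}. The converse of the next statement is \cite[Theorem 1.8]{Hua18}.

\begin{cor}
Let $X$ be the universal cover of the Salvetti complex of a finite graph with no induced 4-cycle. Then all uniform lattices in $\Aut(X)$ are weakly commensurable.
\end{cor}
\begin{proof}
Replace each vertex of the graph by two non-adjacent copies. The Davis complex $\Delta$ of the new graph is the cubical subdivision of $X$ \cite{DJ00}, and $\Aut(X)$ is the group $\Ar$ of Section \ref{sec:rigid}, in which our conjugating elements lie. Suppose that $s,t,a,b,\sigma,\tau$ are as above. One of $a,\sigma a$ is not a copy of the same vertex as $s$, and one of $b,\tau b$ is not a copy of the same vertex as $t$. Together with $s$ and $t$, these two vertices project to an induced 4-cycle of the original graph, a contradiction.
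\end{proof}

\subsection{Proof strategy}

Suppose there is no flexible square, and let $\La$ be a uniform lattice. We must find finite quotients of $\La$, although $\Delta$ need not be relatively hyperbolic and $\La$ need not virtually preserve types in any evident way. Call a residue \emph{rigid} if its type contains no flexible pair. The stabilizer of a rigid residue acts on it discretely, which lets us copy deep finite-index subgroups of $\G$ into $\La$, one rigid residue at a time. Since rigidity is a condition on pairs, the rigid residues are the vertices of a CAT(0) cube complex, modelled on the Deligne complex of \cite{CD95}.

We kill all the copied subgroups at once. For a suitable choice, the quotient of $\La$ acts properly on a CAT(0) cube complex in which any large grid of hyperplanes would produce a flexible square. Agol's theorem then applies, and supplies the separability required by Shepherd's criterion. Making an action proper by Dehn filling is an idea used by Groves and Manning for hyperbolic groups \cite{GM23}, and Huang reached a hyperbolic setting by collapsing tori \cite{Hua18}. The finite quotients of $\G$ that we need come from an adaptation of Otto's amalgamation method \cite{Ott18}.

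Given a flexible square, we have at our disposal only one cyclic symmetry for each diagonal. The two symmetries may have different orders and need not commute. We construct an irreducible lattice in a product of trees with these local actions, and use it to twist a $\G$-set. When the orders are distinct primes, irreducibility comes from Burnside's $p^aq^b$ theorem.

\subsection{Structure of the paper}

Section \ref{sec:rigid} introduces rigid residues, and Section \ref{sec:quot} constructs the finite quotients of $\G$. Section \ref{sec:fill} carries out the filling, and Section \ref{sec:sep} proves that (6) implies (1). Sections \ref{sec:neck} and \ref{sec:wild}, which are independent of Sections \ref{sec:quot}--\ref{sec:sep}, prove Theorem \ref{thm:wild}.

\section{Buildings and rigid residues}\label{sec:rigid}

The building depends only on $\cG$ and the $q_i$. We therefore take each $G_i$ to be cyclic with a chosen generator, so that $D$ acts on $\G$. For $J\subset I$ let $\G_J=\langle G_i:i\in J\rangle$. The \emph{chambers} are the elements of $\G$, and a \emph{residue of type $J$} is a coset $c\G_J$. Distinct chambers in a coset of $G_i$ are \emph{$i$-adjacent}, and we measure distances between chambers in the resulting graph. Call $J$ \emph{spherical} if it spans a clique. The vertices of $\Delta$ are the residues of spherical type, and its cubes are the intervals in the poset of these residues. We write stabilizers with subscripts, as in $\La_R$.

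The subgroup $\Ar<\Aut(\Delta)$ preserving the cardinality of the type of each vertex has finite index. It preserves chambers, adjacency and the poset structure \cite[Propositions 4.10 and 4.11]{She24}. We will use the following two theorems.

\begin{thm}[{\cite[Theorem 1.1, Remark 1.2 and Section 9]{She24}}]\label{thm:She}
Let $\La<\Ar$ be a uniform lattice in which every finite-index subgroup of a finite intersection of hyperplane stabilizers is separable. Then $g\La g^{-1}$ is commensurable to $\G$ for some $g\in\Ar$.
\end{thm}

\begin{thm}[{\cite{Ago13,HW08}}]\label{thm:Agol}
If a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex, then its quasiconvex subgroups are separable.
\end{thm}

\begin{lem}\label{lem:local}
For $g\in\Ar$ and $c\in\G$ there is $\pi_g(c)\in D$ such that $g(c\G_J)=g(c)\G_{\pi_g(c)J}$ for all spherical $J$. If $c,c'$ are $i$-adjacent, then $\pi_g(c)$ and $\pi_g(c')$ agree on $\st(i)$.
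\end{lem}
\begin{proof}
The spherical residues containing a given chamber form a copy of the poset of cliques of $\cG$. So $g$ induces an automorphism of $\cG$, which preserves $q_i=|cG_i|$. For the second claim, note that $cG_i$ and $c\G_{\{i,j\}}$ contain $c'$ for every $j\in\lk(i)$.
\end{proof}

\begin{defn}(Rigid residues and admissible subgroups)\\
A set $C\subset I$ is \emph{rigid} if it contains no flexible pair, and a residue is \emph{rigid} if its type is. A subgroup $N<[\G,\G]$ is \emph{admissible} if it is normal, $D$-invariant and of finite index in $\G$. For a residue $R$, let $N(R)$ be the group of permutations of $R$ induced by the stabilizer of $R$ in $N$.
\end{defn}

Spherical sets are rigid. If $C$ is rigid, then each $i\in C$ with $q_i\geq3$ is adjacent to the rest of $C$. Hence $\G_C=F_C\times W_C$, where $F_C$ is the product of these $G_i$ and $W_C$ is a right-angled Coxeter group. If $N$ is admissible then $N\cap\G_C<W_C$.

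\begin{lem}\label{lem:rigid}
Let $R=c\G_C$ be rigid, let $N$ be admissible, and let $g\in\Ar$.
\begin{enumerate}
\item $gR=g(c)\G_{\delta C}$, where $\delta=\pi_g(c)$. In particular $gR$ is a rigid residue.
\item $gN(R)g^{-1}=N(gR)$.
\item $N(R)$ has finite index in the group of permutations of $R$ induced by its $\Ar$-stabilizer.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $c',c''\in R$ are $i$-adjacent. Then $\pi_g(c')^{-1}\pi_g(c'')$ fixes $\st(i)$ pointwise. As $i\in C$ and $C$ is rigid, it fixes $C$ pointwise. So $\pi_g(c')$ agrees with $\delta$ on $C$ for all $c'\in R$, which proves (1).

When $q_j=2$ a chamber has only one $j$-adjacent chamber. It follows that
\[g(cfw)=g(c)\,f'\,\delta(w)\qquad(f\in F_C,\ w\in W_C)\]
for some bijection $f\mapsto f'$ from $F_C$ to $F_{\delta C}$. The group $N(R)$ consists of the maps $cfw\mapsto cfnw$ with $n\in N\cap\G_C$, so (2) follows. The formula also shows that the permutation group in (3) has finite point stabilizers. Since $N(R)$ has finitely many orbits, this proves (3).
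\end{proof}

\section{Finite quotients and coset complexes}\label{sec:quot}

For $a\in I$, let $\rho_a$ be the endomorphism of $\G$ that kills $G_a$ and fixes the other vertex groups. These retractions commute. We abbreviate $C\setminus\{a\}$ to $C-a$.

Suppose $N\lhd\G$ satisfies $\rho_a(N)<N$ for all $a$, and write $Q_C$ for the image of $\G_C$ in $Q=\G/N$. The retractions descend to $Q$. Hence $Q_C\cap Q_{C'}=Q_{C\cap C'}$, and for $g\in Q_C$ and $a,b\in C$ we have
\begin{equation}\label{eq:double}
g\in Q_{C-a}Q_{C-b}\quad\Longleftrightarrow\quad g=\rho_a(g)\,\rho_a\rho_b(g)^{-1}\,\rho_b(g).
\end{equation}
For the forward implication, substitute $g=uv$ with $\rho_a(u)=u$ and $\rho_b(v)=v$. The reverse implication is clear.

\begin{prop}\label{prop:N}
Every finite-index subgroup of $\G$ contains an admissible subgroup $N$ such that:
\begin{enumerate}
\item $\rho_a(N)<N$ for all $a\in I$.
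\item Let $a,b$ be distinct and non-adjacent. If $x,x'\in Q_{I-a}$ and $y,y'\in Q_{I-b}$ satisfy $xy=y'x'$, then $x$ or $y$ lies in $Q_{I-a-b}$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose an admissible $N^0$ inside the given subgroup. By induction on $|C|$, starting with $N_\emptyset=1$, we define finite-index subgroups $N_C\lhd\G_C$, contained in $N^0$, such that
\begin{equation}\label{eq:exact}
N_{C-c}<N_C\quad\text{and}\quad\rho_c(N_C)<N_{C-c}\qquad(c\in C).
\end{equation}
These inclusions give $N_C\cap\G_{C'}=N_{C'}$ for $C'\subset C$. So the groups $Q_C=\G_C/N_C$ are nested and have retractions as above.

Suppose this has been done for the proper subsets of $C$. For distinct non-adjacent $a,b\in C$, glue two finite sets to form
\[Y_C^{ab}=Q_{C-a}\cup_{Q_{C-a-b}}Q_{C-b}.\]
Let $G_i$ act on this set by right multiplication if $i\in C-a-b$. Let $G_a$ act by right multiplication on $Q_{C-b}$ and trivially elsewhere, and let $G_b$ act by right multiplication on $Q_{C-a}$ and trivially elsewhere. The group $\G_{C-a-b}$ preserves both pieces and their intersection, and no relation of $\G_C$ involves both $a$ and $b$. We therefore have a right action of $\G_C$. Define $N_C$ to be the group of $\gamma\in N^0\cap\G_C$ that act trivially on every $Y_C^{ab}$ and satisfy $\rho_c(\gamma)\in N_{C-c}$ for all $c\in C$.

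Only the first inclusion in (\ref{eq:exact}) needs proof. For $c'\neq c$ we have $\rho_{c'}(N_{C-c})<N_{C-c-c'}<N_{C-c'}$ by induction. Now consider a $\G_{C-c}$-orbit in $Y_C^{ab}$. If $c\notin\{a,b\}$ and the orbit meets $Q_{C-a-b}$, then left multiplication by an element of $Q_{C-a-b}$ identifies it with $Y_{C-c}^{ab}$. In every other case the orbit lies in one piece, and is a coset of some $Q_{C'}$ with $C'\subset C-c$, on which $\G_{C-c}$ acts through its retraction to $\G_{C'}$. Either way $N_{C-c}$ acts trivially on it. This completes the induction.

Put $N=N_I$. The construction is $D$-equivariant, so $N$ is admissible, and (1) follows from (\ref{eq:exact}). For (2), suppose $x\notin Q_{I-a-b}$ and apply both sides of $xy=y'x'$ to the point $1\in Y_I^{ab}$. The set $Q_{I-a}\setminus Q_{I-a-b}$ is preserved by $Q_{I-b}$, so it contains $1\cdot xy$. If $y'\notin Q_{I-a-b}$ then, in the same way, $1\cdot y'x'$ lies in $Q_{I-b}\setminus Q_{I-a-b}$, which is impossible. So $y'\in Q_{I-a-b}$, and $y=x^{-1}y'x'\in Q_{I-a}\cap Q_{I-b}$.
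\end{proof}

\begin{defn}(Coset complex)\\
The simplicial complex $\cK(Q_C)$ has a vertex of \emph{type} $a$ for each coset $xQ_{C-a}$ with $a\in C$ and $x\in Q_C$. Vertices span a simplex if the cosets have a common element. Thus simplices correspond to cosets of the subgroups $Q_{C'}$ with $C'\subsetneq C$.
\end{defn}

\begin{lem}\label{lem:coset}
If $N$ is trivial or is as in Proposition \ref{prop:N}, then $\cK(Q_C)$ is flag. In the second case, consecutive vertices of any induced 4-cycle in $\cK(Q_C)$ have types that are adjacent in $\cG$.
\end{lem}
\begin{proof}
To prove flagness it suffices, by induction and translation, to consider a coset $U$ of $Q_{C-c}$ that meets each of the subgroups $Q_{C-a}$ for $a$ in some set $E$. Pick $y_a\in U\cap Q_{C-a}$. For $y\in U$ we have $y_a^{-1}\rho_a(y)=\rho_a(y_a^{-1}y)\in Q_{C-c}$, so $\rho_a(U)\subset U$. Applying all the $\rho_a$ with $a\in E$ to an element of $U$ gives the required common element.

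Now let $(P,U,P',U')$ be an induced 4-cycle with types $(a,b,a',b')$. Then $a\neq b$ and $P\cap P'=U\cap U'=\emptyset$. Translate so that $1\in P\cap U$, and pick $x\in P\cap U'$ and $y\in U\cap P'$. Since $U'$ meets $P'$, we have $x^{-1}y\in Q_{C-b'}Q_{C-a'}$. Put
\[x_1=\rho_{b'}(x)x^{-1}\in Q_{C-a},\qquad y_1=y\rho_{a'}(y)^{-1}\in Q_{C-b}.\]
Applying (\ref{eq:double}) to $x^{-1}y$ and rearranging gives $x_1y_1=\rho_{b'}(y_1)\rho_{a'}(x_1)$. If $a,b$ were non-adjacent, then $x_1$ or $y_1$ would lie in $Q_{C-a-b}$. The first alternative gives $x_1^{-1}\in U\cap U'$ and the second gives $y_1\in P\cap P'$. Both are impossible.
\end{proof}

\section{Filling rigid residues}\label{sec:fill}

In this section and the next, $\La<\Ar$ is a uniform lattice.

\begin{defn}(Fillings)\\
A \emph{filling} of $\La$ consists of a subgroup $N$ as in Proposition \ref{prop:N} and a subgroup $Z_R<\La_R$ for each rigid residue $R$, such that:
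\begin{enumerate}
\item $Z_R$ acts faithfully on $R$, with image $N(R)$;
\item $\lambda Z_R\lambda^{-1}=Z_{\lambda R}$ for all $\lambda\in\La$;
\item $Z_R\cap\La_{R'}=Z_{R'}$ for all residues $R'\subset R$.
\end{enumerate}
\end{defn}

Note that $Z_R$ has finite index in $\La_R$, and is trivial when $R$ is a chamber.

\begin{lem}\label{lem:deep}
Fillings exist. We may require $N$ to lie in a given finite-index subgroup of $\G$ and, for finitely many $R$, require $Z_R$ to lie in a given finite-index subgroup of $\La_R$.
\end{lem}
\begin{proof}
Let $R$ be rigid of type $C$. The group $\La_R$ acts on $R$ with finite kernel and finitely many orbits. By Lemma \ref{lem:rigid}(3), it has a finite-index subgroup that is an extension of a finite-index subgroup of $W_C$ by a finite kernel. Finite-index subgroups of $W_C$ are virtually compact special, so they are residually finite and good in the sense of Serre \cite[Proposition 3.8]{MZ16}. An extension of such a group by a finite kernel is residually finite \cite[I.2.6, Exercise 2]{Ser97}. Hence $\La_R$ is residually finite.

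We can therefore choose, $\La$-equivariantly, finite-index subgroups $M_R\lhd\La_R$ such that $M_R$ acts faithfully on $R$ through a subgroup of $[\G,\G](R)$. We choose them inside the prescribed subgroups. Each $M_R$ acts freely on $R$.

If $R'\subset R$ are rigid, then $M_R\cap M_{R'}$ has finite index in $\La_{R'}$, because $R'$ lies in only finitely many residues. There are finitely many $\La$-orbits of such pairs, and $\G$ retracts onto the stabilizer of each residue. So by Proposition \ref{prop:N} and Lemma \ref{lem:rigid}(2), we can choose $N$, inside the prescribed subgroup, so that $N(R')$ lies in the image of $M_R\cap M_{R'}$ for every pair $R'\subset R$, including $R'=R$. Set
\[Z_R=\{\lambda\in M_R:\lambda|_R\in N(R)\}.\]
Then (1) holds, and (2) follows from Lemma \ref{lem:rigid}(2).

For (3), let $\lambda\in Z_{R'}$. Since $M_{R'}$ is faithful on $R'$, the choice of $N$ gives $\lambda\in M_R$. Thus $\lambda$ acts on $R$ as some $\gamma\in\G$. On $R'$ this element agrees with an element of $N$, so $\gamma\in N$ and $\lambda\in Z_R$. Hence $Z_{R'}<Z_R\cap\La_{R'}$. Both groups act freely on $R'$ with the same orbits as $N(R')$, so they are equal.
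\end{proof}

\begin{defn}(The complex of rigid residues)\\
Let $X$ be the cube complex whose vertices are the rigid residues and whose cubes are the intervals in the poset of rigid residues. For an arbitrary residue $S$, let $X_S$ be the subcomplex spanned by the rigid residues contained in $S$. In particular $X_\G=X$.
\end{defn}

By Lemma \ref{lem:rigid}(1), $\La$ acts cocompactly on $X$. If $S$ has type $J$, then $\G_J$ is the direct limit of the groups $\G_C$ with $C\subset J$ rigid, since spherical sets are rigid. Hence $X_S$ is simply connected \cite[II.12.20]{BH99}.

The link of a vertex $R$ of type $C$ is a join $\Lk^+(R)*\Lk^-(R)$, coming from the \emph{upward} edges (to larger residues) and the \emph{downward} edges. The vertices of $\Lk^+(R)$ are the $i\notin C$ with $C\cup\{i\}$ rigid. They span a simplex when no two of them form a flexible pair, so $\Lk^+(R)$ is flag. Also $\Lk^-(R)\cong\cK(\G_C)$. Thus $X$ is CAT(0) by Lemma \ref{lem:coset}. The link of $R$ in $X_S$ is the full subcomplex obtained by omitting the upward vertices outside $J$, so $X_S$ is convex.

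Fix a filling. Let $Z_S$ be the group generated by the $Z_R$ with $R\subset S$ rigid; this agrees with the earlier notation when $S$ is rigid. Put
\[Z=Z_\G\lhd\La,\qquad\bar\La=\La/Z,\qquad\bar X_S=Z_S\backslash X_S,\qquad\bar X=Z\backslash X.\]
The group $Z_R$ fixes every rigid residue containing $R$, by property (3). So
\begin{equation}\label{eq:link}
Z_R\backslash\Lk(R)\cong\Lk^+(R)*\cK(Q_C),
\end{equation}
and this is a finite flag complex.

\begin{prop}\label{prop:CAT0}
For every residue $S$ and every rigid $R\subset S$, we have $Z_S\cap\La_R=Z_R$. The quotient $\bar X$ is a CAT(0) cube complex with links (\ref{eq:link}), on which $\bar\La$ acts properly and cocompactly. The natural map $\bar X_S\to\bar X$ is an embedding with convex image.
\end{prop}
\begin{proof}
Triangulate $X_S$ by chains $\kappa=(R_0\subsetneq\dots\subsetneq R_k)$. The group $Z_S$ acts on this triangulation without inversions. The associated complex of groups has fundamental group $Z_S$, because $X_S$ is simply connected.

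Put $Z_\kappa=Z_{R_0}$. By property (3), $Z_\kappa=Z_{R_j}\cap\La_\kappa$ for every $j$. So $Z_\kappa$ is normal in the stabilizer of $\kappa$, and $Z_{\kappa'}\cap\La_\kappa=Z_\kappa$ for each face $\kappa'$ of $\kappa$. Dividing the local group at each $\kappa$ by $Z_\kappa$ therefore gives a new complex of groups with injective structure maps. Its fundamental group is the quotient of $Z_S$ by the normal closure of the $Z_\kappa$ \cite[III.$\mathcal C$.3.7]{BH99}, which is trivial.

The new local development at $\kappa$ is the quotient of the old one by $Z_{R_0}$. In the cubical metric, it is an open subset of the Euclidean cone on $Z_{R_0}\backslash\Lk(R_0,X_S)$. This link is a full subcomplex of (\ref{eq:link}), so it is flag. Hence the new complex of groups is non-positively curved. By \cite[III.$\mathcal C$.4.17]{BH99} it is developable, and its simply connected development is CAT(0). Developability means that the local groups inject into the trivial fundamental group. Thus $Z_S\cap\La_R=Z_R$, the development is $\bar X_S$, and its links are the complexes $Z_R\backslash\Lk(R,X_S)$.

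Taking $S=\G$ proves the claims about $\bar X$; the vertex stabilizers in $\bar\La$ are the finite groups $\La_R/Z_R$. For general $S$, the map $\bar X_S\to\bar X$ embeds links as full subcomplexes. It is therefore a local isometry of CAT(0) cube complexes, and so a convex embedding.
\end{proof}

\section{Hyperbolicity and separable subgroups}\label{sec:sep}

Throughout this section we assume that $\cG$ has no flexible square.

\begin{prop}\label{prop:hyp}
For every filling, $\bar X$ is hyperbolic.
\end{prop}
\begin{proof}
The group $Z$ need not preserve types, so we first define a relation on hyperplanes of $\bar X$ that does not depend on them. Take a square dual to crossing hyperplanes $V$ and $W$, and lift it to $X$. The types of its top and bottom vertices differ by two elements of $I$. Say that $V$ and $W$ \emph{commute} if these elements are adjacent in $\cG$. This is independent of the lift by Lemma \ref{lem:rigid}(1). It is independent of the square because any two squares dual to $V$ and $W$ are connected through 3-cubes, each of which lifts to $X$.

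Orient the edges of $\bar X$ upward. Parallel edges are consistently oriented, so each hyperplane has an upper and a lower side. Suppose $V,V'$ are disjoint and no hyperplane separates them. Then their carriers share a vertex, at which the two dual edges span no square. Since (\ref{eq:link}) is a join, these edges are both downward or both upward. In the first case the upper sides of $V$ and $V'$ face each other, and we call $(V,V')$ a \emph{peak}. In the second case the lower sides do, and we call it a \emph{valley}.

Suppose $\bar X$ is not hyperbolic. Then it contains arbitrarily large grids \cite[Section 3]{Gen19}: there are two chains of nested hyperplanes, each of length at least five, such that every member of one crosses every member of the other. A hyperplane that separates two members of one chain also crosses every member of the other. So we may refine both chains until consecutive members are not separated by any hyperplane. Peaks and valleys then alternate along each chain. We obtain subchains $V_1,\dots,V_4$ and $W_1,\dots,W_4$, each with the pattern peak, valley, peak.

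Let $k,l\in\{1,3\}$. By the Helly property, the carriers of $V_k,V_{k+1},W_l,W_{l+1}$ share a vertex. The four dual edges there are downward, and form an induced 4-cycle in some $\cK(Q_C)$. By Lemma \ref{lem:coset}, each of $V_k,V_{k+1}$ commutes with each of $W_l,W_{l+1}$. So every $V_i$ commutes with every $W_j$.

Now take a vertex common to the carriers of $V_2,V_3,W_2,W_3$, and lift it to $R\in X$. The four dual edges are upward, and so give vertices $i_2,i_3,j_2,j_3\in I$ of $\Lk^+(R)$. Since $i_2,i_3$ are distinct and are not joined in $\Lk^+(R)$, they form a flexible pair. So do $j_2,j_3$. Each $i_k$ is adjacent in $\cG$ to each $j_l$, because $V_k$ commutes with $W_l$. This is a flexible square, a contradiction.
\end{proof}

\begin{prop}\label{prop:sep}
Let $P<\La$ preserve a residue $S$ and have finitely many orbits in $S$. Then $P$ is separable in $\La$.
\end{prop}
\begin{proof}
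The group $P$ acts cocompactly on $X_S$, and $P\cap\La_R$ has finite index in $\La_R$ for each rigid $R\subset S$. By Lemma \ref{lem:deep} we may restrict attention to fillings with $Z_S<P$. The image of $P$ in the hyperbolic group $\bar\La$ acts cocompactly on the convex subcomplex $\bar X_S$, so it is quasiconvex. By Theorem \ref{thm:Agol}, $PZ$ is separable in $\La$. Given $\lambda\notin P$, it remains to find such a filling with $\lambda\notin PZ$.

First suppose that $\lambda S=S$. It is enough to show that $Z\cap\La_S=Z_S$. Let $z\in Z\cap\La_S$ and let $c\in S$ be a chamber. Since $\bar X_S$ embeds in $\bar X$, we have $zc=z'c$ for some $z'\in Z_S$. But $Z\cap\La_c=Z_c=1$, so $z=z'$.

Now suppose that $\lambda S\neq S$. Replacing $\lambda$ by $\lambda^{-1}$ if necessary, pick $c\in S$ with $\lambda c\notin S$. Let $x$ be the vertex of $X_S$ closest to $\lambda c$, and take the normal cube path from $x$ to $\lambda c$ \cite[Section 3]{NR98}. Recall that a path of cubes, crossed diagonally, is normal if at each intermediate vertex every edge of the outgoing cube is distinct from, and spans no square with, some edge of the incoming cube. Such a path crosses no hyperplane twice.

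Normality of our path is witnessed by finitely many pairs of distinct non-adjacent vertices in links. Pairs in $\Lk^+(R)$ remain distinct and non-adjacent in (\ref{eq:link}). A pair in $\Lk^-(R)$ consists of disjoint cosets $x_1\G_{C-a}$ and $x_2\G_{C-b}$. By (\ref{eq:double}), their images in $Q_C$ are disjoint provided that $N$ avoids one particular non-trivial element of $\G$. Since $\G$ is residually finite, we can choose the filling so that the path projects to a normal cube path in $\bar X$.

Let $e$ be an edge of the first cube at $x$. It does not lie in $X_S$, so it is an upward edge whose image does not lie in $\bar X_S$. By convexity, the hyperplane dual to this image misses $\bar X_S$. The projected path crosses that hyperplane exactly once. Hence the image of $\lambda c$ is not in $\bar X_S$, and $\lambda\notin PZ$.
\end{proof}

\begin{proof}[Proof that (6) implies (1) in Theorem \ref{thm:main}]
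After passing to a finite-index subgroup, a given uniform lattice $\La$ lies in $\Ar$. Let $H_1,\dots,H_m$ be hyperplanes of $\Delta$, and let $P_0$ be the intersection of their $\La$-stabilizers. The chambers meeting $H_k$ form a residue $S_k$ \cite[Lemma 5.4]{She24}. In a building, the nearest-point projection of a residue $S'$ to another residue is again a residue, and it lies within bounded distance of $S'$ \cite[Section 5.3]{AB08}. Projecting $S_m$ successively to $S_{m-1},\dots,S_1$ therefore gives a $P_0$-invariant residue $S$ within bounded distance of every $H_k$.

By local finiteness and cocompactness, the tuples $(c,H_1,\dots,H_m)$ with $c\in S$ lie in finitely many $\La$-orbits. So $P_0$ has finitely many orbits in $S$, as do its finite-index subgroups. These subgroups are separable by Proposition \ref{prop:sep}, and Theorem \ref{thm:She} applies.
\end{proof}

\section{Twisted products of necklaces}\label{sec:neck}

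Fix primes $p,p'$, possibly equal, and an integer $n\geq2$. For $i$ in $\Z/p$ or $\Z/p'$, let $[i]$ denote its least non-negative representative.

\begin{defn}(Necklaces)\\
Take an oriented cycle of length $2n+4$ and replace two opposite edges by \emph{bundles} of $p$ parallel edges. Call the resulting graph $\cN$. For $\alpha\in\{1,2\}$, the bundle $\varepsilon^\alpha$ has edges $\varepsilon_i^\alpha$ ($i\in\Z/p$) running from $u_\alpha^-$ to $u_\alpha^+$. These four endpoints are \emph{active}, and the other vertices are \emph{inactive}.

At each vertex we label the incident edges by elements of $\{*\}\cup\Z/p$. At an active vertex, $\varepsilon_i^\alpha$ has label $i$ and the remaining edge has label $*$. At an inactive vertex, the incoming edge has label $*$ and the outgoing edge has label $0$. Define $\cN'$ in the same way using $p'$, with bundle edges $\eta_j^\beta$ from $w_\beta^-$ to $w_\beta^+$.
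\end{defn}

Let $\Theta$ be the square complex obtained from $\cN\times\cN'$ by keeping the 1-skeleton and reattaching each square $\varepsilon_i^\alpha\times\eta_j^\beta$ so that its bottom, top, left and right sides are
\[
\begin{array}{lllll}
(\varepsilon_i^\alpha,w_\beta^-),&(\varepsilon_i^\alpha,w_\beta^+),&(u_\alpha^-,\eta_j^\beta),&(u_\alpha^+,\eta_{j+[i]}^\beta)&\quad\text{if }\alpha=\beta,\\[3pt]
(\varepsilon_i^\alpha,w_\beta^-),&(\varepsilon_{i+[j]}^\alpha,w_\beta^+),&(u_\alpha^-,\eta_j^\beta),&(u_\alpha^+,\eta_j^\beta)&\quad\text{if }\alpha\neq\beta.
\end{array}
\]
In the first case we say that $\varepsilon^\alpha$ \emph{controls} $\eta^\beta$, and in the second that $\eta^\beta$ controls $\varepsilon^\alpha$. Every bundle controls a bundle of the other necklace.

All links of $\Theta$ are complete bipartite. So its universal cover is the product $T\times T'$ of the universal covers of $\cN$ and $\cN'$. The torsion-free group $L=\pi_1\Theta$ acts freely on this product, preserving the factors and the orientations of edges. Let $V$ be the vertex set of $T\times T'$. At each $v=(u,w)\in V$, the labels in $\Theta$ give a labelling $z_v$ of the edges of $T$ at $u$, and a labelling $z'_v$ of the edges of $T'$ at $w$. These labellings are $L$-equivariant.

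Give the oriented edges of $\Theta$ integer weights by
\[m(\varepsilon_i^\alpha,w_\alpha^\pm)=[i],\qquad m(u_\alpha^\pm,\eta_j^\beta)=[j]\quad(\alpha\neq\beta),\]
with $m=0$ on all other positively oriented edges, and with $m$ changing sign under reversal. Lift the weights to $T\times T'$. With the convention $*+k=*$, an edge $e$ from $v$ to $v'$ satisfies
\begin{equation}\label{eq:transport}
z_{v'}=z_v+m(e)\ \text{ if $e$ is vertical},\qquad z'_{v'}=z'_v+m(e)\ \text{ if $e$ is horizontal}.
\end{equation}

\begin{prop}\label{prop:irred}
No finite-index subgroup of a vertex stabilizer $L_u$, $u\in T$, acts trivially on $T$.
\end{prop}
\begin{proof}
All the groups $L_u$ are commensurable, so it suffices to treat one of them.

Suppose first that $p=p'$. The calculation is of the kind used for lamplighter automata, as in \cite{SS20}. Consider the positively oriented rays in $T$ from a lift $u$ of $u_1^-$. Record their successive bundle labels $x_0,y_0,x_1,y_1,\dots$ by the power series $x=\sum x_k\xi^k$ and $y=\sum y_k\xi^k$ over $\mathbb F_p$. Pushing a ray across the vertical edge $\eta_0^1$ replaces $y$ by $y+x/(1-\xi)$. Pushing it across $\eta_0^2$ replaces $x$ by $x+\xi y/(1-\xi)$. Other vertical edges outside the bundles have no effect. So the vertical loop around $\cN'$ through $\eta_0^1$ and $\eta_0^2$ gives an element of $L_u$ that acts on rays by a determinant-one matrix of trace $2+\xi/(1-\xi)^2$. This trace is transcendental over $\mathbb F_p$, so the element has infinite order on $T$.

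Now let $p\neq p'$, and let $K$ and $K'$ be the kernels of the actions of $L$ on $T$ and $T'$. Suppose that $L_u/K$ is finite. Then $L_w/K'$ is also finite for $w\in T'$ \cite[Proposition 1.2]{BM00}. By (\ref{eq:transport}), an element fixing a vertex of $T$ permutes the edges there by a translation of $\Z/p$. Hence $L_u/K$ is a $p$-group, and likewise $L_w/K'$ is a $p'$-group, meaning that its order is a power of $p'$.

The vertex set of $\Theta$ is the product of those of $\cN$ and $\cN'$, so $L=L_wL_u$. Also $L_u\cap KK'=K$, because $L$ acts freely on $V$. Thus $\bar L=L/KK'$ has order $p^k(p')^l$, and for every $u\in T$ the image of $L_u$ in $\bar L$ is a Sylow $p$-subgroup isomorphic to $L_u/K$. The group $\bar L$ is non-trivial, since the loop formed by two edges $\eta_0^\beta,\eta_1^\beta$ rotates the bundle that they control. By Burnside's theorem $\bar L$ is solvable, so it has a non-trivial normal subgroup of prime power order. The remaining argument is symmetric in the two factors, so assume that the prime is $p$. This subgroup lies in the image of every $L_u$.

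Choose $\lambda$ that fixes a vertex of $T$ and represents a non-trivial element of this subgroup. Then $\lambda$ acts non-trivially on $T$, so it fixes some active vertex $u$ and rotates the bundle there by some $r\neq0$. Choose $w\in T'$ incident to a bundle controlled by this one. Let $u_i$ be the other end of the edge at $u$ with $z_{(u,w)}$-label $i$. Then $\lambda u_i=u_{i+r}$.

Since $\lambda\in K'L_{u_i}$, some element of $K'$ takes $(u_i,w)$ to $(u_{i+r},w)$. It fixes $T'$ pointwise, so $z'_{(u_i,w)}=z'_{(u_{i+r},w)}$. By (\ref{eq:transport}), $[i]\equiv[i+r]\pmod{p'}$ for all $i$. As $r$ generates $\Z/p$, we get $0\equiv1\pmod{p'}$, a contradiction.
\end{proof}

\section{Incommensurable lattices}\label{sec:wild}

Suppose that $\cG$ has a flexible square with diagonals $\{s,a\}$ and $\{t,b\}$. After possibly swapping $s$ and $a$, there is an automorphism $\sigma$ of $\G$ that fixes $\G_{\st(s)}$ pointwise, and under which the generator $a_0$ of $G_a$ has an orbit $a_0,\dots,a_{p-1}$ of prime length $p$. Indeed, if $q_a\geq3$ we can use inversion in $G_a$, and otherwise we use a suitable power of an element of $D$. Index the orbit so that $\sigma a_i=a_{i+1}$. Let $A'$ be the set of types of the $a_i$, and put $A=A'\cup\{s\}$. Define $\tau,p',b_j,B',B$ in the same way for $\{t,b\}$.

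The set $A'$ is disjoint from $\st(s)$, so $\G_A=\G_{A'}*G_s$. Since $\tau$ fixes $s$ and $a$, both are adjacent to all of $B$. Then $\sigma$ fixes $B$ pointwise, so all of $A$ is adjacent to all of $B$. Thus
\[\G_{A\cup B}=\G_A\times\G_B,\qquad\sigma\text{ fixes }\G_B,\qquad\tau\text{ fixes }\G_A.\]
The group $H=\langle\sigma,\tau\rangle$ permutes the vertex groups, fixes $G_s$ and $G_t$ pointwise, and preserves $A$, $B$, $\st(s)$ and $\st(t)$. It acts on $\Ab=\prod_{i\in I}G_i$.

Fix $n\geq2$ and take $T$, $T'$, $V$ and $L$ from Section \ref{sec:neck}. Identify the labels $*$ and $i$ in $T$ with the elements $1$ and $a_i$ of $\Ab$, and similarly in $T'$ using the $b_j$. Translation of labels then becomes the action of $\sigma$ or $\tau$.

\subsection{A twisted $\G$-set}

Choose $(u_0,w_0)\in V$ so that $u_0$ and the terminal vertex $u_1$ of its outgoing edge are both inactive. Use $\ell_u=z_{(u,w_0)}$ and $\ell'_w=z'_{(u_0,w)}$ as reference labellings. For $v=(u,w)$, let $M(v)$ be the total weight of the vertical geodesic from $(u,w_0)$ to $v$, and let $M'(v)$ be that of the horizontal geodesic from $(u_0,w)$ to $v$. Put
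\[\varphi(v)=\sigma^{M(v)}\tau^{M'(v)},\qquad f_\lambda(v)=\varphi(\lambda v)^{-1}\varphi(v)\in H\quad(\lambda\in L).\]
Clearly $f_{\mu\lambda}(v)=f_\mu(\lambda v)f_\lambda(v)$.

\begin{lem}\label{lem:cocycle}
Let $v=(u,w)\in V$ and $\lambda\in L$.
\begin{enumerate}
\item $f_\lambda(v)\ell_u(\varepsilon)=\ell_{\lambda u}(\lambda\varepsilon)$ for each edge $\varepsilon$ of $T$ at $u$, and similarly for $T'$.
\item If $v,v'$ are joined by a horizontal edge, then $f_\lambda(v)$ and $f_\lambda(v')$ agree on $\G_{\st(s)}$. If they are joined by a vertical edge, these automorphisms agree on $\G_{\st(t)}$.
\end{enumerate}
\end{lem}
\begin{proof}
By (\ref{eq:transport}) we have $z_v=\varphi(v)\ell_u$ and $z'_v=\varphi(v)\ell'_w$, so (1) follows from equivariance of the labels. On $\G_{\st(s)}$, the automorphism $f_\lambda(v)$ acts as $\tau^{M'(v)-M'(\lambda v)}$. This exponent does not change along a horizontal edge $e$, because $m(\lambda e)=m(e)$. The vertical case is the same.
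\end{proof}

Let $\Omega=V\times\Ab$. We define an involution $\iota_s$ of $\Omega$. Write $x\in\Ab$ as $x'x''$, where $x'$ is supported on $\st(s)$ and $x''$ on its complement. If the $s$-coordinate of $x$ is trivial and $x''=\ell_u(\varepsilon)$ for an edge $\varepsilon$ joining $u$ to $u'$, put
\[\iota_s\big((u,w),x\big)=\big((u',w),\,x'\ell_{u'}(\varepsilon)\big).\]
Let $\iota_s$ fix all other points. Define $\iota_t$ in the same way using $T'$.

The map $\iota_s$ depends only on $u$ and on the coordinates outside $\lk(s)$, and it changes only $u$ and the coordinates in $A'\subset\lk(t)$. So it commutes with $\iota_t$, and with multiplication by $G_i$ for $i\in\lk(s)$. The symmetric statement holds for $\iota_t$. We therefore get a right action of $\G$ on $\Omega$ as follows. For $i\notin\{s,t\}$, the group $G_i$ acts by multiplication on $\Ab$. The groups $G_s$ and $G_t$ act by multiplication conjugated by $\iota_s$ and $\iota_t$ respectively.

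If $J$ is spherical then $\G_J$ acts freely on $\Omega$. Indeed, $\iota_s$ is used only if $s\in J$, in which case $J\cap A'=\emptyset$, and likewise for $\iota_t$. So $\G_J$ acts on the $J$-coordinates by multiplication.

Let $L$ act on $\Omega$ by $\lambda(v,x)=(\lambda v,f_\lambda(v)x)$. This action is free and has finitely many orbits. By Lemma \ref{lem:cocycle} it commutes with $\iota_s$ and $\iota_t$. Hence, for $\omega=(v,x)$ and $y\in G_i$,
\begin{equation}\label{eq:equiv}
\lambda(\omega\cdot y)=\lambda(\omega)\cdot f_\lambda(v)(y).
\end{equation}
In particular $L$ permutes the $\G$-orbits.

Put $\omega_0=((u_0,w_0),a_1)$, and let $\nu(c)\in V$ be the first component of $\omega_0\cdot c$ for $c\in\G$. The map $\nu$ is 1-Lipschitz. Only $G_s$ moves it horizontally, and only $G_t$ moves it vertically.

\begin{defn}(The lattices $\La_n$)\\
A \emph{lift} of $\lambda\in L$ is a map $g:\G\to\G$ such that $\omega_0\cdot g(1)=\lambda\omega_0$ and
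\begin{equation}\label{eq:lift}
g(cy)=g(c)\,f_\lambda(\nu(c))(y)\qquad(c\in\G,\ y\in G_i,\ i\in I).
\end{equation}
Let $\La_n$ be the set of all lifts of elements of $L$.
\end{defn}

\begin{lem}\label{lem:lattice}
$\La_n$ is a uniform lattice in $\Ar$ that acts freely on $\Delta$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:cocycle}(2), $f_\lambda(\nu(c))$ and $f_\lambda(\nu(cy))$ agree on $\G_{\st(i)}$ when $y\in G_i$. So the rule (\ref{eq:lift}) respects the defining relations of $\G$, and every admitted value of $g(1)$ extends to a unique lift. By (\ref{eq:equiv}) we have $\omega_0\cdot g(c)=\lambda(\omega_0\cdot c)$ for all $c$. Thus $\nu(g(c))=\lambda\nu(c)$, and $g$ determines $\lambda$.

The cocycle identity shows that lifts compose. The lifts of the identity are the left multiplications by elements of the stabilizer $\G_{\omega_0}$. So $\La_n$ is a group, and it is an extension of the $L$-stabilizer of the orbit $\omega_0\G$ by the kernel $\G_{\omega_0}$. It acts freely on chambers, with finitely many orbits. The agreement on stars shows that lifts permute the spherical residues and preserve the cardinalities of their types. Hence $\La_n$ is a uniform lattice in $\Ar$.

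An element fixing a point of $\Delta$ has finite order and preserves a spherical residue $c\G_J$. It lies in $\G_{\omega_0}$ because $L$ is torsion-free. It is then trivial because $\G_J$ acts freely on $\Omega$.
\end{proof}

\subsection{Failure of residual finiteness}

By (\ref{eq:lift}), $\La_n$ permutes the residues of type $A$, those of type $B$ and those of type $A\cup B$. So the stabilizer $\La^0<\La_n$ of $\G_A\times\G_B$ acts cocompactly on this product and preserves its factors. In particular $\La^0$ is finitely generated.

On this residue $\nu$ is a product $\nu_1\times\nu_2$ of equivariant maps to the vertex sets of $T$ and $T'$. Both maps are onto: to cross an edge of $T$, use $\G_{A'}$ to reach its label and then apply a suitable element of $G_s$. Let $P<\La^0$ be the stabilizer of $1\in\G_A$ for the action on the first factor. It is commensurated in $\La^0$ and acts cocompactly on $\G_B$. Its image in $L$ therefore has finite index in $L_{u_0}$. By Proposition \ref{prop:irred},
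\begin{equation}\label{eq:P}
\text{no finite-index subgroup of $P$ acts trivially on $T$.}
\end{equation}

\begin{prop}\label{prop:nonRF}
$\La_n$ is not residually finite.
\end{prop}
\begin{proof}
As in \cite{Wis96,BM00}, we find a centralizer that is not separable. Let $y$ generate $G_s$, and put
\[k=(a_1^{-1}a_0)\,y\,a_1\,y^{-1}\,a_1^{-1}\,y\,(a_0^{-1}a_1)\,y^{-1}\in\G_A.\]
The edge from $u_0$ to $u_1$ has label $a_0$ at $u_0$ and label $1$ at $u_1$, while $a_1$ is not a label at either vertex. Suppressing $w_0$, the eight syllables of $k$ move $\omega_0=(u_0,a_1)$ successively to
\[(u_0,a_0),\ (u_1,y),\ (u_1,a_1y),\ (u_1,a_1),\ (u_1,1),\ (u_0,a_0y),\ (u_0,a_1y),\ (u_0,a_1).\]
So $k\in\G_{\omega_0}\cap\G_A<\La^0$. Let $E$ be the centralizer of $k$ in $\La^0$.

Every $P$-conjugate of $k$ acts trivially on $\G_B$ and moves $1\in\G_A$ a distance $|k|$. There are only finitely many such elements of $\La^0$, so $P'=P\cap E$ has finite index in $P$.

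If $x$ lies in the $E$-orbit of $1\in\G_A$, then $|x^{-1}kx|=|k|$. The element $k$ is cyclically reduced of length eight in $\G_{A'}*G_s$, so its centralizer in $\G_A$ is infinite cyclic. Hence these $x$ lie in finitely many cosets $\langle k\rangle x$. The map $\nu_1$ is constant on each such coset, so $E$ has a finite orbit in $T$.

Suppose that $\La^0$ is residually finite. Then $E$ is separable, so it contains the profinite closure $\overline{P'}$ of $P'$ in $\La^0$. This closure is commensurated, since $P'$ is. A separable commensurated subgroup of a finitely generated group has a finite-index subgroup that is normal in the whole group \cite{CKRW20}. Let $E_0<\overline{P'}$ be such a subgroup. It has a finite orbit in $T$, so its fixed set is a non-empty $\La^0$-invariant subtree. Since $\La^0$ acts cocompactly and $T$ has no leaves, this subtree is all of $T$. But $E_0\cap P$ has finite index in $P$, contradicting (\ref{eq:P}).
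\end{proof}

\subsection{Distinguishing the lattices}

An \emph{arrow} is a pair of chambers $(c,cy)$ with $1\neq y\in G_i$. It is \emph{parallel} to the arrows $(c\gamma,c\gamma y)$ with $\gamma\in\G_{\lk(i)}$. The group $\Ar$ preserves parallelism, by Lemma \ref{lem:local}.

\begin{defn}(Singular chambers)\\
Let $\La<\Ar$ be a uniform lattice. A chamber $c$ is \emph{singular} for $\La$ if there are distinct arrows $e,e'$ starting at $c$ such that every finite-index subgroup of $\La$ contains an element taking $e$ to an arrow parallel to $e'$. Let $r(\La)\in[0,\infty]$ be the supremum, over all chambers, of the distance to the set of singular chambers.
\end{defn}

The number $r(\La)$ is unchanged by passing to a commensurable lattice, and by conjugating in $\Ar$.

\begin{prop}\label{prop:r}
We have $n/2\leq r(\La_n)<\infty$.
\end{prop}
\begin{proof}
Suppose that no chamber is singular. There are finitely many orbits of pairs of arrows with a common origin. So some finite-index normal subgroup $\La'\lhd\La_n$ takes no arrow to an arrow parallel to a different one with the same origin. For $x\in\G_A$ and $y\in G_i$ with $i\in A$, the arrows $(xx',xx'y)$ with $x'\in\G_B$ are all parallel. Hence an element of $\La'\cap\La^0$ that fixes a point of the factor $\G_A$ also fixes its neighbours. It follows that $\La'\cap P$ acts trivially on $\G_A$, and so on $T$. This contradicts (\ref{eq:P}). The singular set is thus non-empty and $\La_n$-invariant, so $r(\La_n)<\infty$.

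Next we show that $c$ is not singular if both coordinates of $v=\nu(c)$ are inactive. Suppose a lift $g$ of $\lambda$ takes $(c,cy)$ to an arrow parallel to $(c,cy')$, where $y'\in G_i$. Then $g(c)\in c\G_{\lk(i)}$ and $f_\lambda(v)(y)=y'$. We claim that $f_\lambda(v)$ fixes $y'$, so that $y=y'$.
\begin{itemize}
\item If $s,t\in\lk(i)$, then all of $H$ fixes $y'$.
\item If $s,t\notin\lk(i)$, then $\lambda v=\nu(g(c))=v$, so $\lambda=1$.
\item If $s\in\lk(i)$ and $t\notin\lk(i)$, then $v$ and $\lambda v$ have the same inactive $T'$-coordinate. Horizontal edges at this height have weight zero, so $M'(v)=M'(\lambda v)=0$. Thus $f_\lambda(v)$ is a power of $\sigma$, which fixes $y'\in\G_{\st(s)}$. The remaining case is symmetric.
\end{itemize}
Each of $T$ and $T'$ has a vertex at distance at least $n/2$ from all active vertices. Since $\nu$ is onto and 1-Lipschitz, the lower bound follows.
\end{proof}

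\begin{proof}[Proof of Theorem \ref{thm:wild}]
By Proposition \ref{prop:r}, the numbers $r(\La_n)$ take infinitely many values. As $\Ar$ has finite index in $\Aut(\Delta)$, only finitely many values of $r$ occur within one weak commensurability class. So infinitely many of the $\La_n$ are pairwise not weakly commensurable. By Lemma \ref{lem:lattice} their quotients are finite cube complexes with universal cover $\Delta$, and no two of these have a common finite cover. Their fundamental groups are not residually finite by Proposition \ref{prop:nonRF}.
\end{proof}

This also completes the proof of Theorem \ref{thm:main}.

\end{document}
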